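\documentclass[letterpaper,12pt,oneside,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm,hyperref}
\usepackage[margin=1in]{geometry}
\numberwithin{equation}{section}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Prob}{\mathbb P}
\newcommand{\cZ}{\mathcal Z}
\newcommand{\cY}{\mathcal Y}
\newcommand{\cW}{\mathcal W}
\newcommand{\cR}{\mathcal R}
\newcommand{\fA}{\mathfrak A}
\DeclareMathOperator{\sh}{sh}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}
\newtheorem{proposition}{Proposition}[section]
\newtheorem{lemma}[proposition]{Lemma}
\newtheorem{corollary}[proposition]{Corollary}
\newtheorem{theorem}[proposition]{Theorem}
\theoremstyle{definition}
\newtheorem{definition}[proposition]{Definition}

\begin{document}

\title{On the arctic curve of the six-vertex model}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove the arctic curve conjectures of Colomo--Pronko and Colomo--Pronko--Zinn-Justin. For the six-vertex model with domain wall boundary conditions and arbitrary positive weights with $\Delta<1$, the boundaries of the four frozen corners converge to the predicted curves. We also show that, in a square of size $n$, the extent of a frozen corner in any non-axial direction differs from the prediction by $O(n^{1/3}\log^{2/3}n)$.

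The proof combines (a) a random walk interpretation of the Izergin--Korepin determinant; (b) a Schwarz lemma for the associated orthogonal polynomials; (c) a triangle inequality for partition functions, which holds in the whole disordered phase and takes the place of monotonicity.
\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}\label{sc:intro}

The six-vertex model with domain wall boundary conditions \cite{K} is a probability measure on collections of $n$ up-right paths in an $n\times n$ square of vertices. One path enters each row from the left, one path leaves each column through the top, and no edge is used twice. Two paths that meet at a vertex are understood to touch without crossing. The probability of a configuration is
\begin{equation}\label{eq:measure}
Z_n^{-1}\,a^{N_a}b^{N_b}c^{N_c},\qquad a,b,c>0.
\end{equation}
Here $N_a$ counts the vertices with none or all of their edges occupied, $N_b$ those crossed by a single straight path, and $N_c$ those at which a single path turns. The phase of the model is determined by $\Delta=(a^2+b^2-c^2)/(2ab)$.

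These are the path ensembles that define Borodin's symmetric rational functions $F_\lambda$ \cite{B}, in the case of spin $\frac12$ and $\lambda=(n-1,\dots,1,0)$. For $\Delta>1$ the vertex weights can be made stochastic, and a detailed asymptotic analysis is possible, see e.g. \cite{BCG}. Much less is known about typical configurations when $\Delta<1$. One expects four frozen regions at the corners of the square, separated from the rest by a deterministic \emph{arctic curve}.

At the free fermion point $\Delta=0$ this is the arctic circle theorem \cite{JPS}, \cite{CEP}, and the fluctuations have order $n^{1/3}$ \cite{J}. Colomo and Pronko \cite{CP} predicted the curve for $|\Delta|<1$, and together with Zinn-Justin \cite{CPZ} they did so for $\Delta<-1$. A second heuristic derivation, the \emph{tangent method}, is due to Colomo and Sportiello \cite{CS}.

Aggarwal \cite{A} made the tangent method rigorous for $a=b=c$, that is, for uniformly random alternating sign matrices. His proof uses monotonicity of the height function, which requires $c\ge\max(a,b)$. For the same weights, Ayyer, Chhita and Johansson \cite{ACJ} found the fluctuations of the frozen boundary in the diagonal direction. For general weights, the partition function \cite{BL} and the neighborhoods of the points where the curve touches the square \cite{GL} are understood. To our knowledge, the curve itself has been established only for $\Delta=0$ and for $a=b=c$.

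The goal of this paper is to establish it for all $\Delta<1$. Up to a common factor, such weights have the form
\begin{equation}\label{eq:weights}
a=\sh(\gamma-t),\qquad b=\sh(\gamma+t),\qquad c=\sh 2\gamma,\qquad |t|<\gamma.
\end{equation}
Here $\sh=\sin$ and $\gamma<\pi/2$ if $|\Delta|<1$, $\sh\xi=\xi$ if $\Delta=-1$, and $\sh=\sinh$ if $\Delta<-1$. In the first two cases set $\vartheta(\xi)=\sin(\pi\xi/2\gamma)$. In the third case set
\begin{equation}\label{eq:theta}
\vartheta(\xi)=e^{-\xi^2/2\gamma}\sinh\xi\,\prod_{j\ge1}(1-e^{2\xi-4\gamma j})(1-e^{-2\xi-4\gamma j}),
\end{equation}
which is a multiple of the Jacobi function $\theta_1(\pi\xi/2\gamma)$ with nome $e^{-\pi^2/2\gamma}$. Let $\sigma=\gamma-t$, $\xi^*=\sigma-\xi$, and
\[
p(\xi)=\frac{\sh 2\gamma}{\sh\xi\,\sh(2\gamma-\xi)},\quad r(\xi)=p(\xi^*),\quad
\psi(\xi)=\frac{d}{d\xi}\log\frac{\sh\xi}{\vartheta(\xi)},\quad \Psi(\xi)=\psi(\xi)+\psi(\xi^*).
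\]

We write $(x,y)$ for the vertex in column $x$, counted from the left, and row $y$, counted from the \emph{top}. The frozen region at the corner $(n,n)$ is empty. It is bounded by the outermost path $\Gamma_n$, which joins $(1,n)$ to $(n,1)$. Let $\fA$ be the envelope of the lines
\begin{equation}\label{eq:lines}
p(\xi)(1-x)+r(\xi)(1-y)=\Psi(\xi),\qquad 0<\xi<\sigma.
\end{equation}
This is the curve of \cite{CP}, \cite{CPZ}.

\begin{theorem}\label{th:curve}
Let $\Delta<1$. Then $\fA$ is a convex arc in $[0,1]^2$ that joins the side $y=1$ to the side $x=1$. Let $\fA^+$ be the union of $\fA$ and the two segments of these sides that connect it to $(0,1)$ and $(1,0)$. For every $\epsilon>0$ there is $C>0$ such that
\[
\Prob\bigl(\operatorname{dist}(n^{-1}\Gamma_n,\fA^+)>\epsilon\bigr)\le Ce^{-n/C},
\]
where $\operatorname{dist}$ is the Hausdorff distance.
\end{theorem}

By the symmetries of the square, the opposite corner is described by the same curve, and the other two corners by the curve with $t$ replaced by $-t$. We derive Theorem \ref{th:curve} from a finer statement.

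\begin{theorem}\label{th:rate}
Let $\Delta<1$, let $I\subset(0,\sigma)$ be a compact interval, and set
\[
d_n(\xi)=\min_{(x,y)\in\Gamma_n}\bigl(p(\xi)(n-x)+r(\xi)(n-y)\bigr).
\]
There is $C>0$ such that for all $n\ge1$, $\xi\in I$ and $0<s\le n$,
\[
\Prob\bigl(|d_n(\xi)-n\Psi(\xi)|>s\bigr)\le Cn^C\exp\Bigl(-\frac{s^{3/2}}{Cn^{1/2}}\Bigr).
\]
\end{theorem}

Thus $d_n(\xi)=n\Psi(\xi)+O(n^{1/3}\log^{2/3}n)$ with high probability. The exponent $\frac13$ is the one predicted by Kardar--Parisi--Zhang universality, and it is attained at $\Delta=0$. We do not prove a matching lower bound for other weights. Nor do we treat the second, inner phase boundary expected for $\Delta<-1$.

The proof has three ingredients.

$\bullet$\quad We change the spectral parameters of one row and one column, and read the partition function as a statement about an additional random path that probes the frozen corner. This idea comes from the tangent method \cite{CS}, and in particular from its doubly refined version proposed by Sportiello, cf. \cite{DR}. We use it for parameters near the locus where a vertex weight changes sign. On one side of this locus, the Izergin--Korepin determinant shows that the corner is not too large. On the other side, if $c\ge a$, it bounds the probability that the probe hits the other paths, and so shows that the corner is not too small.

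$\bullet$\quad We estimate the determinant from above, with only a polynomial loss, by the maximum principle in a strip. The function $\vartheta$ enters through the Green function of the strip. No Riemann--Hilbert analysis is needed.

$\bullet$\quad When $c<a$, paths gain weight by touching, and the hitting argument fails. We use instead that for $|\Delta|\le1$ partition functions are stable polynomials in their boundary variables. This yields a triangle inequality that decouples the two halves of the outermost path. Stability was used for the symmetric exclusion process by Borcea, Br\"and\'en and Liggett \cite{BBL}. A related triangle inequality, for arrow-reversal symmetric six-vertex partition functions, was found by Cai, Liu and Lu \cite{CLL}.

The paper is organized as follows. Section \ref{sc:weights} deals with the weights of a single path. Section \ref{sc:IK} contains the identities of Izergin--Korepin type, and Section \ref{sc:estimates} contains the estimates for them. In Section \ref{sc:triangle} we prove the triangle inequality. Theorems \ref{th:curve} and \ref{th:rate} are proved in Section \ref{sc:proofs}. Section \ref{sc:special} lists some special cases.

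\section{Vertex weights and single paths}\label{sc:weights}

We fix the weights \eqref{eq:weights} and take $n$ large. In all estimates, spectral parameters range over a fixed compact subinterval of $(0,\sigma)$ that is invariant under $\xi\mapsto\xi^*$ and contains $I$ in its interior. The letter $C$ denotes constants that depend only on these data. We write $F\preceq G$ for $F\le Cn^CG$.

Set
\[
A(\xi)=\sh(\sigma-\xi),\quad B(\xi)=\sh(2\gamma-\sigma+\xi),\quad Y(\xi)=\frac{A(\xi)}{B(\xi)},\quad X(\xi)=Y(\xi^*).
\]
Then $A(0)=a$, $B(0)=b$, $A(\xi^*)=\sh\xi$, and
\begin{equation}\label{eq:AB}
A(\xi)B(\eta)-A(\eta)B(\xi)=c\,\sh(\eta-\xi).
\end{equation}
It follows that $p=(\log X)'$, $r=-(\log Y)'=c/(AB)$, and
\begin{equation}\label{eq:XY}
1-\frac baX(\xi)=\frac{cA(\xi)}{aB(\xi^*)},\qquad 1-\frac baY(\xi)=\frac{cA(\xi^*)}{aB(\xi)}.
\end{equation}
We also need the functions
\[
g(\xi)=\log\Bigl|\frac{\vartheta(\xi^*)}{\vartheta(\xi)}\Bigr|,\qquad \Lambda(\xi)=\log\frac{B(\xi)}{B(\xi^*)}-g(\xi),\qquad L=\Lambda'.
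\]
Both $g$ and $\Lambda$ change sign under $\xi\mapsto\xi^*$.

\begin{lemma}\label{lm:functions}
On $(0,\sigma)$ we have $(p/r)'<0$, $g'<0$, $L=p+r-\Psi$, and $\max(p,r)<L<p+r$.
\end{lemma}

\begin{proof}
By \eqref{eq:XY}, $p/r=(a-bX)/(a-bY)$. Since $X'>0$ and $Y'<0$, the first claim follows.

The function $\vartheta$ is odd, and $\vartheta(\xi+2\gamma)=-\vartheta(\xi)$. On $(0,2\gamma)$, $-(\log\vartheta)''$ equals $(\pi/2\gamma)^2/\sin^2(\pi\xi/2\gamma)$ if $\Delta\ge-1$, and $\gamma^{-1}+\sum_{j\in\Z}\sinh^{-2}(\xi+2\gamma j)$ if $\Delta<-1$. In each case it exceeds $-(\log\sh)''=\sh^{-2}\xi$. Hence $\vartheta'/\vartheta$ decreases on $(0,2\gamma)$, while $\psi$ increases from $\psi(0)=0$. Therefore
\[
-g'(\xi)=\frac{\vartheta'}{\vartheta}(\xi)-\frac{\vartheta'}{\vartheta}(2\gamma-\sigma+\xi)>0.
\]
Differentiating the definitions gives $p+r-L=\Psi>0$ and $L-p=\psi(2\gamma-\sigma+\xi)-\psi(\xi)>0$. Replacing $\xi$ by $\xi^*$ gives $L>r$.
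\end{proof}

For a point $v=(x,y)$ and $m\ge1$ define
\[
f_\xi(v)=X(\xi)^xY(\xi)^{-y},\qquad \ell_\xi(v)=p(\xi)x+r(\xi)y,\qquad D_m(\xi;v)=\ell_\xi(v)-mL(\xi),
\]
\begin{equation}\label{eq:Phi}
\Phi_m(\xi_1,\xi_2;v)=e^{m(\Lambda(\xi_1)-\Lambda(\xi_2))}\,\frac{f_{\xi_2}(v)}{f_{\xi_1}(v)}=\exp\Bigl(-\int_{\xi_2}^{\xi_1}D_m(\zeta;v)\,d\zeta\Bigr).
\end{equation}
The line \eqref{eq:lines}, dilated by $n$, is $D_n(\xi;\cdot)=0$. Moreover, $n\Psi(\xi)-d_n(\xi)$ is the maximum of $D_n(\xi;\cdot)$ over the vertices occupied by paths.

By \emph{reflection} we mean the map $(x,y)\mapsto(y,x)$ combined with the reversal of all paths. It preserves \eqref{eq:measure}, and $f_{\xi^*}(y,x)=1/f_\xi(x,y)$, $\ell_{\xi^*}(y,x)=\ell_\xi(x,y)$.

It is convenient to divide all vertex weights by $a$, so that empty vertices have weight $1$. We call the resulting partition functions \emph{normalized}, and set $\cZ_n=Z_n/a^{n^2}$. The weight $w(\pi)$ of a single up-right path $\pi$ in $\Z^2$ is the product over its interior vertices of $b/a$ for a straight passage and $c/a$ for a turn.

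Extend $f_\xi$ to edges directed up or right. If $e$ ends at $v$, let $f_\xi(e)=f_\xi(v)$ for horizontal $e$ and $f_\xi(e)=\kappa f_\xi(v)$ for vertical $e$, where $\kappa=B(\xi)/B(\xi^*)$. The relations \eqref{eq:XY} say that
\[
1=\frac baX+\frac ca\,\kappa Y,\qquad \kappa=\frac caX+\frac ba\,\kappa Y.
\]
Thus $w(e,e')f_\xi(e')/f_\xi(e)$, for consecutive edges $e,e'$, are the transition probabilities of a Markov chain. We call it the \emph{$\xi$-walk}. It reaches every column to its right almost surely, and so
\begin{equation}\label{eq:harmonic}
\sum_\pi w(\pi)f_\xi(\operatorname{end}\pi)=f_\xi(e),
\end{equation}
where $\pi$ starts with $e$ and ends on its first arrival in a given column.

\begin{lemma}\label{lm:halfplane}
Let $m\le n$ and $v\in\{0,\dots,m\}^2$. Consider paths $\pi$ such that $\ell_\zeta>\ell_\zeta(v)$ at all vertices of $\pi$ other than $v$.

\textbf{(i)} If $\xi\ge\zeta$, then $f_\xi(v)\preceq\sum_\pi w(\pi)f_\xi(\operatorname{end}\pi)$. The sum is over such paths that leave $v$ to the right and end on first arrival in column $m+1$.

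\textbf{(ii)} If $\xi\le\zeta$, then $1/f_\xi(v)\preceq\sum_\pi w(\pi)/f_\xi(\operatorname{start}\pi)$. The sum is over such paths that start in row $m+1$ with a step up and end by entering $v$ from below.
\end{lemma}

\begin{proof}
Part (ii) is the reflection of (i). For (i), let $\xi^+=\xi+1/n$, and run the $\xi^+$-walk from the edge to the right of $v$. Then $M=f_\xi/f_{\xi^+}$ is a positive martingale. On an edge that ends at $v'$ we have $-n\log M=\bar\ell(v')+O(1)$, where $\bar\ell$ is the average of $\ell_{\zeta'}$ over $\zeta'\in[\xi,\xi^+]$.

If $v'$ lies up and to the right of $v$ and $\ell_\zeta(v')\le\ell_\zeta(v)$, then $\bar\ell(v')\le\bar\ell(v)$, because $p/r$ decreases. Fix a large constant $K$. With probability at least $1/C$, the first $K$ steps go to the right. After that, a visit to $\{\ell_\zeta\le\ell_\zeta(v)\}$ would multiply $M$ by at least $e^{1/n}$. By the maximal inequality, this has probability at most $e^{-1/n}$.

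So the walk satisfies the constraint with probability at least $1/(Cn)$, which proves (i) with $f_{\xi^+}$ in place of $f_\xi$. All the endpoints lie within distance $Cn$ of the origin, where the ratio of these two functions is bounded above and below.
\end{proof}

\section{Identities of Izergin--Korepin type}\label{sc:IK}

The goal of this section is to compute two refined partition functions and to interpret them in terms of paths. Formulas of this kind in terms of orthogonal polynomials are known, see \cite{ZJ}, \cite{CP05}. We include the derivation because the normalizations matter.

Give the vertex $(i,j)$ the weights $A(\xi_i+\eta_j)$, $B(\xi_i+\eta_j)$, $c$. The Izergin--Korepin formula \cite{I}, \cite{ICK} states that the domain wall partition function is then
\begin{equation}\label{eq:IK}
\frac{\prod_{i,j}A(\xi_i+\eta_j)B(\xi_i+\eta_j)}{\prod_{i<j}\sh(\xi_i-\xi_j)\sh(\eta_i-\eta_j)}\,\det\bigl[r(\xi_i+\eta_j)\bigr].
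\end{equation}
The function $r$ is a Laplace transform \cite{ZJ}:
\[
r(\xi)=\int e^{\xi x}\mu(dx),\quad \sigma-2\gamma<\xi<\sigma,\qquad \mu(dx)=e^{tx}\rho(x)\,\nu(dx).
\]
Here $\nu$ is the Lebesgue measure if $\Delta\ge-1$, and twice the counting measure on $2\Z$ if $\Delta<-1$. The density is $\rho(x)=\sinh((\frac\pi2-\gamma)x)/\sinh(\frac\pi2x)$ if $|\Delta|<1$, and $\rho(x)=e^{-\gamma|x|}$ otherwise. In all cases
\begin{equation}\label{eq:rho}
C^{-1}e^{-\gamma|x|}\le\rho(x)\le Ce^{-\gamma|x|}.
\end{equation}
Let $P_k$ be the orthonormal polynomials for $\mu$, with leading coefficients $h_k^{-1/2}$, and set
\[
u_k(\xi)=\int P_k(x)e^{\xi x}\mu(dx).
\]

\begin{definition}
Let $Z_{n+1}(\xi,\eta)$ be the partition function of size $n+1$ in which the last column has parameter $\xi$, the last row has parameter $\eta$, and all other parameters vanish. Set
\[
\cR_n(\xi,\eta)=\frac{Z_{n+1}(\xi,\eta)}{c\,B(\xi)^nB(\eta)^nZ_n}.
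\]
Let $\cY_m(j)$ be the normalized partition function of the rectangle with $m$ rows and $m-1$ columns, in which paths enter every row from the left, leave every column through the top, and one path leaves row $j$ to the right.
\end{definition}

\begin{proposition}\label{pr:refined}
For $\xi,\eta\in(0,\sigma)$ we have
\begin{equation}\label{eq:two}
\cR_n(\xi,\eta)=\Bigl(\frac{A(\xi)A(\eta)}{\sh\xi\,\sh\eta}\Bigr)^{n}\Bigl(1-\frac{A(\xi+\eta)B(\xi+\eta)}{c}\sum_{k<n}u_k(\xi)u_k(\eta)\Bigr),
\end{equation}
\begin{equation}\label{eq:one}
\sum_{j=1}^{n+1}\cY_{n+1}(j)\,Y(\xi)^{1-j}=\frac{A(\xi)B(\xi)}{c\sqrt b}\Bigl(\frac{B(\xi)}{\sh\xi}\Bigr)^{n}u_n(\xi)\sqrt{\cZ_n\cZ_{n+1}}.
\end{equation}
\end{proposition}

\begin{proof}
Let $\xi+\eta<\sigma$. Divide \eqref{eq:IK} for size $n+1$ by \eqref{eq:IK} for size $n$, and send the first $n$ row and column parameters to zero. The ratio of the determinants tends to a Schur complement of the moment matrix of $\mu$, and we get
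\[
\frac{Z_{n+1}(\xi,\eta)}{Z_n}=A(\xi+\eta)B(\xi+\eta)\Bigl(\frac{A(\xi)B(\xi)A(\eta)B(\eta)}{\sh\xi\,\sh\eta}\Bigr)^{n}\Bigl(r(\xi+\eta)-\sum_{k<n}u_k(\xi)u_k(\eta)\Bigr).
\]
This is \eqref{eq:two}, which extends to all $\xi,\eta\in(0,\sigma)$ by analyticity.

As $\eta\to0$, the last bracket is $\sqrt{h_n}\,u_n(\xi)\eta^n/n!+O(\eta^{n+1})$. Hence
\[
\frac{Z_{n+1}(\xi,0)}{Z_n}=\frac{(A(\xi)B(\xi))^{n+1}(ab)^n}{\sh^n\xi}\,\frac{\sqrt{h_n}\,u_n(\xi)}{n!},\qquad \frac{Z_{n+1}}{Z_n}=\frac{(ab)^{2n+1}h_n}{n!^2},
\]
where the second formula is the limit $\xi\to0$ of the first. On the other hand, summing over the states of the last column gives
\[
Z_{n+1}(\xi,0)=a^{n(n+1)}\sum_j\cY_{n+1}(j)\,c\,B(\xi)^{j-1}A(\xi)^{n+1-j}.
\]
Eliminating $h_n$ yields \eqref{eq:one}.
\end{proof}

\begin{definition}
Fix $\xi_1,\xi_2\in(0,\sigma)$. A \emph{probe} is an up-right path $\pi$ in $\Z^2$ that starts at some $(i,n+1)$, $i\le n$, with a step up, and ends on its first arrival in column $n+1$, at some $(n+1,j)$. With $o=(n+1,n+1)$, its weight is
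\[
\widehat w(\pi)=w(\pi)\,X(\xi_2)^{n+1-i}\,Y(\xi_1)^{n+1-j}=w(\pi)\,\frac{f_{\xi_2}(o)}{f_{\xi_2}(\operatorname{start}\pi)}\,\frac{f_{\xi_1}(\operatorname{end}\pi)}{f_{\xi_1}(o)}.
\]
A probe is \emph{admissible} for a configuration of size $n$ if its interior vertices lie in the square, and it neither crosses the paths of the configuration nor shares an edge with them. It may touch them, and we let $k(\pi)$ be the number of vertices where it does. Set
\begin{equation}\label{eq:W}
\cW_n=\mathbb E\sum_{\pi\text{ admissible}}\widehat w(\pi)\,(a/c)^{2k(\pi)}.
\end{equation}
\end{definition}

\begin{proposition}\label{pr:probe}
\textbf{(i)} We have
\[
\cR_n(\xi_1,\xi_2^*)=1+\frac{c\,\sh(\xi_2-\xi_1)}{A(\xi_1)A(\xi_2^*)}\,\cW_n.
\]
\textbf{(ii)} If $\xi_1>\xi_2$, then the total weight of all probes is
\[
\cW=\frac{A(\xi_1)A(\xi_2^*)}{c\,\sh(\xi_1-\xi_2)},\qquad\text{and so}\qquad \cW-\cW_n=\cW\,\cR_n(\xi_1,\xi_2^*).
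\]
\end{proposition}

\begin{proof}
Write $\xi=\xi_1$, $\eta=\xi_2^*$, and consider the outermost path in $Z_{n+1}(\xi,\eta)$. If it passes through $o$, the contribution is $cB(\xi)^nB(\eta)^nZ_n$. Otherwise it leaves the last row in a column $i\le n$ and enters the last column in a row $j\le n$. The last row and column then have weight
\[
c^2A(\xi+\eta)\,B(\eta)^{i-1}A(\eta)^{n-i}\,B(\xi)^{j-1}A(\xi)^{n-j}.
\]
The rest of the picture is a configuration of size $n$ together with an admissible probe. A touching vertex has normalized weight $1$ rather than $(c/a)^2$, which explains the last factor in \eqref{eq:W}. Since $A(\xi+\eta)=\sh(\xi_2-\xi_1)$, we obtain (i).

For (ii), sum over the probes with a given $i$ by \eqref{eq:harmonic}. This gives
\[
\cW=\frac{B(\xi_1)}{B(\xi_1^*)}\,Y(\xi_1)\sum_{k\ge1}\Bigl(\frac{X(\xi_2)}{X(\xi_1)}\Bigr)^k
=\frac{A(\xi_1)}{B(\xi_1^*)}\,\frac{Y(\xi_2^*)}{Y(\xi_1^*)-Y(\xi_2^*)},
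\]
and it remains to apply \eqref{eq:AB}.
\end{proof}

\section{Growth estimates}\label{sc:estimates}

In this section we bound the right-hand sides of \eqref{eq:two} and \eqref{eq:one}. The argument is in the spirit of the Bernstein--Walsh lemma, and it uses nothing about $\rho$ except \eqref{eq:rho}.

\begin{proposition}\label{pr:u}
For all $k\ge0$ we have $|u_k(\xi)|\le C(k+1)^3e^{-kg(\xi)}$. If $\xi\ge\sigma/2$, the same bound holds for $\int|P_k(x)|e^{\xi x}\mu(dx)$.
\end{proposition}

\begin{proof}
We may assume that $k$ is large. Consider the strip
\[
S=\{\zeta\in\mathbb C:\ \sigma/2-\gamma<\Re\zeta<\sigma/2\}.
\]
If $\Delta<-1$, then $g$ and $u_k$ are $\mathrm i\pi$-periodic, and we regard $S$ as a cylinder. The function $g$ is harmonic near $\overline S$, except for the singularity $-\log|\zeta|$ at $0$. It vanishes on $\partial S$, because $\vartheta$ is real and $2\gamma$-antiperiodic. If $\Delta\ge-1$, it decays exponentially at infinity. So $g$ is the Green function of $S$, and $|g|\le C/k$ within distance $1/k$ of $\partial S$. We also have
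\begin{equation}\label{eq:vertical}
g(\zeta)\le g(\Re\zeta),\qquad \zeta\in S.
\end{equation}
Indeed, $\partial g/\partial\Im\zeta\le0$ in the upper half of $S$, by the maximum principle. This harmonic function vanishes on the boundary of the upper half away from $0$, and it equals $-\Im\zeta/|\zeta|^2+O(|\zeta|)$ near $0$.

\emph{Case 1: $\xi\le\sigma/2-1/k$.} By orthogonality, $u_k$ vanishes to order $k$ at $0$. By the Cauchy--Schwarz inequality, $|u_k(\zeta)|^2\le r(2\Re\zeta)\le Ck$ on the strip $S$ shrunk by $1/k$ on both sides. The function $\log|u_k|+kg$ is subharmonic and bounded above on this smaller strip. The maximum principle gives $|u_k(\xi)|\le C\sqrt k\,e^{-kg(\xi)}$.

\emph{Case 2: $\xi\ge\sigma/2-1/k$.} Set
\[
Q(\zeta)=\int_{x\ge0}P_k(x)e^{-\zeta x}\nu(dx),\qquad \Re\zeta>0.
\]
This is a rational function of $\zeta$, or of $e^{-2\zeta}$ if $\Delta<-1$. Its only pole is at $\zeta=0$, of order $k+1$. For $\Re\zeta<0$ it equals $-\int_{x<0}P_k(x)e^{-\zeta x}\nu(dx)$.

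By \eqref{eq:rho}, $\int P_k^2\,e^{tx-\gamma|x|}\nu(dx)\le C$. Applying the Cauchy--Schwarz inequality to the two integral representations, we get $|Q|\le C\sqrt k$ outside the strip $S$ enlarged by $1/k$ on both sides. The maximum principle for $\log|Q|-(k+1)g$ now gives
\[
|Q(\zeta)|\le C\sqrt k\,e^{(k+1)g(\zeta)},\qquad \zeta\in\overline S.
\]

Let $\eta=\xi^*-2/k$, so that $0<\eta<\sigma/2$. We recover $P_k(x)$, $x\ge0$, as the integral of $Q(\zeta)e^{\zeta x}\,d\zeta/2\pi\mathrm i$. If $\Delta<-1$, we integrate over the circle $\Re\zeta=\eta$. If $\Delta\ge-1$, we integrate over the boundary of the rectangle $\sigma/2-\gamma\le\Re\zeta\le\eta$, $|\Im\zeta|\le k$. In both cases \eqref{eq:vertical} shows that $g\le g(\eta)+C/k$ on the contour. Thus
\[
|P_k(x)|\le Ck^{3/2}e^{kg(\eta)+\eta x},\qquad x\ge0,\quad x\in\operatorname{supp}\nu.
\]
On the half-line $x\ge0$ we have $e^{\xi x}\mu(dx)\le Ce^{-\xi^*x}\nu(dx)$. The half-line $x<0$ contributes at most $\int|P_k|\,d\mu\le C$. Therefore
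\[
\int|P_k(x)|e^{\xi x}\mu(dx)\le C+Ck^{5/2}e^{kg(\eta)}\le Ck^{5/2}e^{-kg(\xi)},
\]
since $g(\eta)=-g(\xi)+O(1/k)$ and $g(\eta)>0$.
\end{proof}

\begin{corollary}\label{cr:bounds}
\textbf{(i)} For $1\le m\le n$,
\[
\sum_j\cY_m(j)f_\xi(m,j)\preceq e^{m\Lambda(\xi)}\sqrt{\cZ_{m-1}\cZ_m}.
\]
\textbf{(ii)} If $|\xi_1-\xi_2|\ge1/n$, then $|\cR_n(\xi_1,\xi_2^*)|\preceq\Phi_n(\xi_1,\xi_2;o)$.
\end{corollary}

\begin{proof}
Part (i) follows from \eqref{eq:one}, as $X(\xi)B(\xi)/\sh\xi=B(\xi)/B(\xi^*)$.

For (ii), write $\xi=\xi_1$, $\eta=\xi_2^*$, and $\beta=g(\xi)+g(\eta)=g(\xi_1)-g(\xi_2)$. By the definitions,
\[
\Phi_n(\xi_1,\xi_2;(n,n))=\Bigl(\frac{A(\xi)A(\eta)}{\sh\xi\,\sh\eta}\Bigr)^ne^{-n\beta},
\]
and replacing $(n,n)$ by $o$ changes this by a bounded factor. So we must show that the last bracket in \eqref{eq:two} has modulus $\preceq e^{-n\beta}$.

If $\xi_1>\xi_2$, then $\beta<0$, and this is immediate from Proposition \ref{pr:u}. If $\xi_1<\xi_2$, then $\beta\ge1/(Cn)$ and $\xi+\eta<\sigma$. In this case
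\[
r(\xi+\eta)=\sum_{k\ge0}u_k(\xi)u_k(\eta).
\]
To see this, assume by symmetry that $\xi<\sigma/2$. Polynomials are dense in $L^2(\mu)$, since $\mu$ has exponential moments, and so $e^{\xi x}=\sum_k u_k(\xi)P_k(x)$ in $L^2(\mu)$. Integrate this against $e^{\eta x}\mu(dx)$. Termwise integration is justified by Parseval's identity if $\eta<\sigma/2$, and by the second claim of Proposition \ref{pr:u} otherwise. The bracket in \eqref{eq:two} thus equals $r(\xi+\eta)^{-1}\sum_{k\ge n}u_k(\xi)u_k(\eta)$, whose modulus is $\preceq e^{-n\beta}$.
\end{proof}

\section{A triangle inequality}\label{sc:triangle}

The goal of this section is to prove an inequality for partition functions in arbitrary domains. Orient occupied edges up or right, and empty edges down or left. Then exactly two arrows point into each vertex. Given a finite set $V$ of vertices, a \emph{boundary edge} is an edge with exactly one endpoint in $V$.

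\begin{proposition}\label{pr:triangle}
Let $|\Delta|\le1$. Fix the states of all boundary edges of $V$ except four, labeled $1,2,3,4$, in such a way that arrow preservation forces two of these four to point into $V$. Let $q_{ij}$ be the partition function of $V$ with the edges $i$ and $j$ pointing in. Then each of the numbers
\[
\sqrt{q_{12}q_{34}},\qquad\sqrt{q_{13}q_{24}},\qquad\sqrt{q_{14}q_{23}}
\]
is at most the sum of the other two.
\end{proposition}

\begin{proof}
A polynomial is \emph{stable} if it is identically zero, or if it does not vanish when all its variables have positive imaginary part. We use two standard facts.
\begin{enumerate}
\item Stability is preserved by products, by setting a variable to $0$, and by applying a nonnegative linear combination of partial derivatives, see \cite{COSW}, \cite{W}.
\item A quadratic form with nonnegative coefficients is stable if and only if its matrix has at most one positive eigenvalue, see \cite{COSW}.
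\end{enumerate}

Attach a variable to each half-edge of each vertex of $V$, and let it record that the arrow points into this vertex. With compass labels for the half-edges, the generating polynomial of one vertex is
\[
a(z_Wz_S+z_Ez_N)+b(z_Wz_N+z_Ez_S)+c(z_Wz_E+z_Sz_N).
\]
Twice its matrix has eigenvalues $a+b+c$, $a-b-c$, $b-a-c$, $c-a-b$. The last three are nonpositive exactly when $|\Delta|\le1$. So this polynomial is stable, and so is the product of these polynomials over $V$.

An interior edge with half-edge variables $z,z'$ points into exactly one of its endpoints. Since the product has degree at most one in each variable, this condition is imposed by applying $\partial_z+\partial_{z'}$ and then setting $z=z'=0$. The state of a boundary edge is fixed by applying $\partial_z$ or by setting $z=0$. We conclude that $\sum_{i<j}q_{ij}z_iz_j$ is stable.

Hence the symmetric $4\times4$ matrix with zero diagonal and entries $q_{ij}$ has nonpositive determinant. If $T_1,T_2,T_3$ are the three numbers in the statement, this determinant is
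\[
(T_1+T_2+T_3)(T_1-T_2-T_3)(T_2-T_1-T_3)(T_3-T_1-T_2).
\]
If one of the last three factors were positive, the other two would be negative, and the determinant would be positive.
\end{proof}

\section{The frozen boundary}\label{sc:proofs}

In this section we prove the two theorems of the introduction. Fix $\zeta$ and $0<s\le n$. Theorem \ref{th:rate} is trivial for $s\le n^{1/3}$, so we assume $s>n^{1/3}$. Set
\[
\delta=\epsilon_0\sqrt{s/n},
\]
where $\epsilon_0>0$ is a small constant. Then $\delta\ge1/n$, $n\delta^2=\epsilon_0^2s$, and $\delta s=\epsilon_0s^{3/2}n^{-1/2}$. We shall repeatedly use the bound $|\partial_\zeta^2D_m(\zeta;v)|\le Cn$, valid for $m\le n$ and $v\in[0,n]^2$. Let $M(\zeta)$ be the maximum of $D_n(\zeta;\cdot)$ over the occupied vertices. Theorem \ref{th:rate} is the combination of the next two propositions.

\begin{proposition}\label{pr:outer}
$\Prob(M(\zeta)>s)\preceq e^{-\delta s}$.
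\end{proposition}

\begin{proof}
Set $\xi_1=\zeta+\delta$ and $\xi_2=\zeta-\delta$. Let $v$ be a vertex of the square with $D_n(\zeta;v)>s$. Since $L>0$, \eqref{eq:Phi} gives
\begin{equation}\label{eq:small}
\Phi_m(\xi_1,\xi_2;v)\le\exp(-2\delta s+Cn\delta^3)\le e^{-\delta s},\qquad m\le n.
\end{equation}
We treat the two cases $c\ge a$ and $|\Delta|\le1$. Together they cover all $\Delta<1$.

\smallskip
\emph{Case 1: $c\ge a$.} The factor $(a/c)^{2k(\pi)}$ in \eqref{eq:W} is at most $1$. A probe that crosses $v$ horizontally is not admissible when $v$ is occupied. Let $\cW(v)$ be the total weight of such probes. By Proposition \ref{pr:probe}(ii) and Corollary \ref{cr:bounds}(ii),
\[
\Prob(v\text{ is occupied})\,\cW(v)\le\cW-\cW_n=\cW\,\cR_n(\xi_1,\xi_2^*)\preceq\Phi_n(\xi_1,\xi_2;o).
\]
Apply Lemma \ref{lm:halfplane}(i) at $v$, and Lemma \ref{lm:halfplane}(ii) at the left neighbor of $v$. This gives
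\[
\frac{\Phi_n(\xi_1,\xi_2;o)}{\Phi_n(\xi_1,\xi_2;v)}=\frac{f_{\xi_2}(o)}{f_{\xi_2}(v)}\,\frac{f_{\xi_1}(v)}{f_{\xi_1}(o)}\preceq\cW(v).
\]
By \eqref{eq:small}, $\Prob(v\text{ is occupied})\preceq e^{-\delta s}$. It remains to sum over $v$.

\smallskip
\emph{Case 2: $|\Delta|\le1$.} We consider the models of all sizes $m\le n$ together, placing the $m$th one in $\{1,\dots,m\}^2$. List the vertices of the $n\times n$ square with $D_n(\zeta;\cdot)>s$ in the order of decreasing $\ell_\zeta$. Since $L>\max(p,r)$, for large $n$ we have:
\begin{equation}\label{eq:inside}
\text{if $D_n(\zeta;(x,y))>0$ and $x,y\le n$, then $x,y\ge2$.}
\end{equation}

Let $v=(x,y)$ be a vertex of the list, and let $R$ be the set of the preceding ones. Let $\cZ^R_m$ be the part of $\cZ_m$ that comes from configurations leaving $R$ empty. Assume inductively that
\begin{equation}\label{eq:induction}
\cZ_m^R\ge\tfrac12\cZ_m\qquad\text{for all }m\le n.
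\end{equation}
Define $\alpha_m\in[0,\pi/2]$ by letting $\sin^2\alpha_m$ be the conditional probability, in the model of size $m$, that $v$ is occupied given that $R$ is empty. Then $\alpha_m=0$ for $m<\max(x,y)$.

Let $m\ge\max(x,y)$. When $R$ is empty, so are the edges to the right of $v$ and below $v$. Hence $v$ is either empty, or a path enters it through its left edge $e_1$ and leaves through its upper edge $e_2$. Let $e_{\rm in}$ be the entrance of row $m$, and $e_{\rm out}$ the exit of column $m$.

Apply Proposition \ref{pr:triangle} to $V=\{1,\dots,m\}^2\setminus(R\cup\{v\})$ and these four edges. The entrances of the first $m-1$ rows and the exits of the first $m-1$ columns are occupied, and the remaining boundary edges are empty. Write $q(\cdot)$ for the normalized partition function, listing the occupied edges among the four. Then
\begin{align*}
q(\varnothing)&=\cZ^R_{m-1}\cos^2\alpha_{m-1},& q(e_{\rm in},e_{\rm out},e_1,e_2)&=\tfrac ac\,\cZ^R_m\sin^2\alpha_m,\\
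q(e_{\rm in},e_{\rm out})&=\cZ^R_m\cos^2\alpha_m,& q(e_1,e_2)&=\tfrac ac\,\cZ^R_{m-1}\sin^2\alpha_{m-1}.
\end{align*}
Each of these two lines is a complementary pair in the sense of the proposition. The third pair is $q(e_{\rm in},e_1)$, $q(e_2,e_{\rm out})$. So the triangle inequality reads
\begin{equation}\label{eq:angles}
\sin^2(\alpha_m-\alpha_{m-1})\le\frac ca\,\frac{q(e_{\rm in},e_1)\,q(e_2,e_{\rm out})}{\cZ^R_{m-1}\cZ^R_m}.
\end{equation}

In a configuration counted by $q(e_{\rm in},e_1)$, one path ends by entering $v$. If $x<m$, continue this path straight through $v$, and then through vertices with $\ell_\zeta>\ell_\zeta(v)$, until it reaches column $m$. By \eqref{eq:inside}, the continuation stays in the square. Thus after $v$ it uses only vertices of $R$, which were empty.

The result is a configuration counted by some $\cY_m(j)$. Its weight is the product of the weights of the two parts, and it determines both of them. By Lemma \ref{lm:halfplane}(i) and Corollary \ref{cr:bounds}(i),
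\[
q(e_{\rm in},e_1)\,f_{\xi_1}(v)\preceq\sum_j\cY_m(j)f_{\xi_1}(m,j)\preceq e^{m\Lambda(\xi_1)}\sqrt{\cZ_{m-1}\cZ_m}.
\]
If $x=m$, this holds with no continuation. By reflection,
\[
q(e_2,e_{\rm out})/f_{\xi_2}(v)\preceq e^{-m\Lambda(\xi_2)}\sqrt{\cZ_{m-1}\cZ_m}.
\]

Substituting these bounds into \eqref{eq:angles}, and using \eqref{eq:induction} and \eqref{eq:small}, we get $(\alpha_m-\alpha_{m-1})^2\preceq e^{-\delta s}$. Summing over $m$,
\[
\sin^2\alpha_m\le C_1n^{C_1}e^{-\delta s}\qquad\text{for all }m\le n,
\]
with $C_1$ independent of $v$. We may assume that $C_1n^{C_1+2}e^{-\delta s}\le\frac12$, as otherwise there is nothing to prove. The list has at most $n^2$ vertices, so \eqref{eq:induction} persists to its end. Taking $m=n$, we obtain $\Prob(M(\zeta)>s)\le C_1n^{C_1+2}e^{-\delta s}$.
\end{proof}

\begin{proposition}\label{pr:inner}
$\Prob(M(\zeta)<-s)\preceq e^{-\delta s/8}$.
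\end{proposition}

\begin{proof}
The vertices $(1,n)$ and $(n,1)$ are always occupied, so we may assume that $D_n(\zeta;\cdot)<-s$ at both of them. At $(n,n)$ this function is positive, by Lemma \ref{lm:functions}. Hence the line $D_n(\zeta;\cdot)=-s$ meets $[1,n]^2$ in a segment $J$ that runs from the side $y=n$ to the side $x=n$.

On $J$ we have
\[
D_n(\zeta+\delta;\cdot)+D_n(\zeta-\delta;\cdot)\le-2s+Cn\delta^2<0.
\]
Reflection exchanges the roles of the two summands, so we may assume that the first one is negative somewhere on $J$. Set $\xi_1=\zeta$ and $\xi_2=\zeta+\delta$. Starting from the side $y=n$, take the first point of $J$ at which $D_n(\xi_2;\cdot)\le s/2$. Round both of its coordinates up to get a vertex $v$. Then
\[
-s\le D_n(\xi_1;v)\le-s+C,\qquad D_n(\xi_2;v)\le s/2+C,
\]
and either $v$ lies in row $n$, or $D_n(\xi_2;v)\ge s/2$. The trapezoid rule in \eqref{eq:Phi} gives
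\begin{equation}\label{eq:small2}
\Phi_n(\xi_1,\xi_2;v)\le\exp(-\delta s/4+C\delta+Cn\delta^3)\le Ce^{-\delta s/8}.
\end{equation}

Let $\mathcal E$ be the event that $M(\xi_1)<-s$ and $M(\xi_2)\le s/2$. Consider the probes that enter $v$ from below and leave it to the right, and that satisfy $\ell_{\xi_2}>\ell_{\xi_2}(v)$ before $v$ and $\ell_{\xi_1}>\ell_{\xi_1}(v)$ after $v$. If $v$ lies in row $n$, such a probe has no interior vertices before $v$.

On $\mathcal E$, all the interior vertices of these probes are unoccupied. They also lie in the square: a vertex beyond its left or upper side would have a smaller value of $\ell_{\xi_2}$ or $\ell_{\xi_1}$ than the occupied vertex $(1,n)$ or $(n,1)$, respectively. So on $\mathcal E$ these probes are admissible, with $k(\pi)=0$. Both parts of Lemma \ref{lm:halfplane} now give
\[
\Prob(\mathcal E)\,\frac{\Phi_n(\xi_1,\xi_2;o)}{\Phi_n(\xi_1,\xi_2;v)}\preceq\cW_n.
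\]
Since $\xi_2-\xi_1\ge1/n$, Proposition \ref{pr:probe}(i) and Corollary \ref{cr:bounds}(ii) give
\[
\cW_n\preceq\cR_n(\xi_1,\xi_2^*)\preceq\Phi_n(\xi_1,\xi_2;o).
\]
By \eqref{eq:small2}, $\Prob(\mathcal E)\preceq e^{-\delta s/8}$. Finally, Proposition \ref{pr:outer} with $s/2$ in place of $s$ shows that $\Prob(M(\xi_2)>s/2)\preceq e^{-\delta s/8}$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{th:curve}]
The point $K(\xi)$ of the envelope is the solution of
\[
\ell_\xi(K)=L(\xi),\qquad (\partial_\xi\ell_\xi)(K)=L'(\xi).
\]
This linear system is nondegenerate because $(p/r)'<0$.

Fix $\xi$ and a small $\tau>0$. By Theorem \ref{th:rate}, outside an event of exponentially small probability we have $|M(\zeta)|\le\tau^2n$ for $\zeta=\xi$ and $\zeta=\xi\pm\tau$. Let $v\in\Gamma_n$ be a vertex at which $M(\xi)$ is attained. Then $|D_n(\xi;v)|\le\tau^2n$ and $D_n(\xi\pm\tau;v)\le\tau^2n$. Taylor's formula gives $|\partial_\xi D_n(\xi;v)|\le C\tau n$, and hence $|v/n-K(\xi)|\le C\tau$.

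Thus, up to an exponentially small probability, $n^{-1}\Gamma_n$ passes arbitrarily close to any given finite set of points of $\fA$. It follows that $\fA\subset[0,1]^2$. Using Theorem \ref{th:rate} once more, it also follows that $\ell_\xi(K(\xi'))\le L(\xi)$ for all $\xi,\xi'$. So the lines \eqref{eq:lines} support $\fA$, and $\fA$ is a convex arc that is monotone in both coordinates.

For $K(\xi)=(x,y)$ we have
\[
1-x=\frac{(\Psi/r)'}{(p/r)'},\qquad 1-y=\frac{\Psi-p\,(1-x)}{r}.
\]
The functions $\Psi$ and $r$ are analytic at $0$, while $p$ has a simple pole there. Hence $K(\xi)\to(1,\,1-ab\,\psi(\sigma)/c)$ as $\xi\to0$. By reflection, the other end of $\fA$ lies on the side $y=1$.

Finally, $n^{-1}\Gamma_n$ is a monotone path in $[0,1]^2$ whose ends tend to $(0,1)$ and $(1,0)$. If such a path passes close to a sufficiently fine net of $\fA$, then it lies within Hausdorff distance $\epsilon$ of $\fA^+$.
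\end{proof}

\section{Special cases}\label{sc:special}

The aim of this section is to spell out the results for a few choices of the weights.

\subsection{Free fermions}
For $\gamma=\pi/4$ and $t=0$, the curve $\fA$ is a quarter of the circle inscribed in the square \cite{CP}. Theorem \ref{th:curve} then recovers the arctic circle.

\subsection{Alternating sign matrices}
Take $a=b=1$. Then \eqref{eq:measure} gives an alternating sign matrix a weight $c^2$ for each entry $-1$, and $\Delta=1-c^2/2$. Theorems \ref{th:curve} and \ref{th:rate} apply to every such weighted enumeration with $c>0$. For $c=1$ we have $\gamma=\sigma=\pi/3$ and
\[
\Psi(\xi)=\cot\xi+\cot(\pi/3-\xi)-\frac{3}{\sin3\xi}.
\]
The envelope is an arc of the ellipse $x(1-x)+y(1-y)+(1-x)(1-y)=\frac14$, cf. \cite{CP}, and Theorem \ref{th:curve} recovers the result of \cite{A} for the square. Only Case 1 of Proposition \ref{pr:outer} is needed here. For $c<1$ there is no monotonicity, and the proof goes through Section \ref{sc:triangle}.

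\subsection{The antiferroelectric limit}
Let $\Delta<-1$ and $t=0$. As $\gamma\to\infty$, we have $p(\gamma/2)=r(\gamma/2)\to2$ and $\Psi(\gamma/2)\to1$. So the diagonal tangent to $\fA$ tends to the line $x+y=\frac32$. This line is a side of the diamond inscribed in the square, which the vertices of weight $c$ fill in the limit $c\to\infty$.

\end{document}
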